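\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{introtree}{Theorem \ref{Ttree}}
\newtheorem*{intromono}{Theorem \ref{Tmono}}
\newtheorem*{introend}{Corollary \ref{Cend}}
\newtheorem*{introirr}{Corollary \ref{Cirr}}

\newcommand{\calh}{\mathcal H}
\newcommand{\calo}{\mathcal O}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{Chains of elliptic curves and the hyperelliptic $p$-rank strata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give short proofs of the three main theorems of Achter and Pries on the
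stratum $\calh_g^f$ of hyperelliptic curves of genus $g$ and $p$-rank $f$ in odd
characteristic $p$. These concern its degeneration to trees of elliptic curves,
its $\ell$-adic monodromy, and the endomorphism ring of its generic Jacobian. We
show that each component degenerates to trees of every possible shape, and we
read off the monodromy from the Hasse--Witt matrix near a chain of supersingular
elliptic curves. The argument also covers genus $3$ and $p$-rank $0$, and shows
that $\calh_g^f$ is irreducible for $f\ge1$.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and an algebraically closed field $k$ of characteristic $p$.
The $p$-rank of a stable curve $C/k$ is the stable rank of Frobenius on
$H^1(C,\calo_C)$. Smooth hyperelliptic curves of genus $g$ and $p$-rank $f$ form
a locally closed substack $\calh_g^f$ of the moduli stack $\overline\calh_g$ of
stable hyperelliptic curves.

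Achter and Pries proved three theorems about the irreducible components of
$\calh_g^f$ \cite{AP}. This paper gives a more elementary proof of all three.
Their principal geometric result \cite[Thm.~3.11]{AP} is that the closure of each
component contains some tree of elliptic curves of $p$-rank $f$. We prove it in
the following form.

\begin{introtree}
Let $g\ge2$ and $0\le f\le g$, and let $S$ be an irreducible component of
$\calh_g^f$. Choose a tree with $g$ vertices, each of degree at most $4$, and
choose $f$ of its vertices. Then the closure of $S$ in $\overline\calh_g$ contains
a tree of elliptic curves with this dual graph, whose ordinary components are
exactly the chosen ones.
\end{introtree}

Write $\mathsf M_\ell(S)$ and $\mathsf M_{\ZZ_\ell}(S)$ for the images of
$\pi_1(S)$ acting on the $\ell$-torsion and on the $\ell$-adic Tate module of the
Jacobian.

\begin{intromono}
Let $S$ be an irreducible component of $\calh_g^f$ and let $\ell\ne p$ be an odd
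prime. Assume that $1\le f\le g$, or else that $f=0$, $g\ge3$ and $\ell>p$. Then
$\mathsf M_\ell(S)\cong\Sp_{2g}(\ZZ/\ell)$ and
$\mathsf M_{\ZZ_\ell}(S)\cong\Sp_{2g}(\ZZ_\ell)$.
\end{intromono}

\begin{introend}
If $g\ge2$ and $(g,f)\ne(2,0)$, then the Jacobian at each geometric generic point
of $\calh_g^f$ has endomorphism ring $\ZZ$.
\end{introend}

These statements contain \cite[Thms.~5.2, 5.7 and 4.6]{AP}. For $f=0$, that paper
assumes $g\ge4$ and excludes an unspecified finite set of primes $\ell$. Its
proof for $f=0$ passes through the classification of endomorphism algebras, Oort's
theorem on supersingular hyperelliptic curves of genus three, unitary and Hilbert
modular varieties, representations of Mumford type, and theorems of Larsen--Pink
and Serre. None of these is used here. Besides standard facts on moduli of
curves, we use the dimension formula of Glass and Pries and the classical geometry
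of genus two.

The existence of some tree takes one dimension count and a three-line induction
(Lemma~\ref{Lboundary} and Proposition~\ref{Psome}). Moving in genus two then
changes the tree into any other, in particular into a chain. Near a chain of
supersingular elliptic curves, the Hasse--Witt matrix is the universal symmetric
tridiagonal matrix. Consequently the closed $p$-rank stratum has one branch there
if $f\ge1$, and at most $p+1$ if $f=0$. At level $\ell^n$, all conjugates of a
component pass through one such chain. There are therefore too few of them for
the symplectic group to permute nontrivially. The monodromy argument needs no
induction on $g$. It also avoids comparing the monodromy of $S$ with that of its
boundary, which is delicate where the closure of $S$ is not normal.

Theorem~\ref{Ttree} answers the first two questions of \cite[\S3.7]{AP}. For
$f\ge1$ we also obtain the answer to the third. It was suggested by the
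computations of \cite{BDGPY}, and conjectured there for $f=g-1$ and $f=g-2$.

\begin{introirr}
If $1\le f\le g$, then $\calh_g^f$ is irreducible.
\end{introirr}

Several ideas are borrowed. Degeneration by dimension counts comes from
\cite{FvdG,GP,AP}. Sliding a node to a branch point, exchanging two adjacent
elliptic curves in genus two, and generating the symplectic group by overlapping
subgroups all occur in \cite{AP}. Proposition~\ref{Plocal} extends a genus two
calculation of Koblitz \cite{Kob}. Lemma~\ref{Ljacobi} uses a $p$-linear version
of the classical correspondence between tridiagonal matrices and Hankel
determinants, which goes back to Stieltjes (see \cite{Mos}). The use of the Hodge
index theorem in Lemma~\ref{Lhodge} is modelled on Nori's weak Lefschetz theorem
\cite{Nori}.

Section~\ref{Sback} lists the facts that we quote. Section~\ref{Sbound} proves
the degeneration theorem and does not depend on the later sections.
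Section~\ref{Slocal} contains the local calculation, and Section~\ref{Smono}
deduces the remaining results.

\section{Background}\label{Sback}

\subsection{Moduli spaces and stratifications}

Let $B_g=\overline M_{0,2g+2}$. This is a smooth projective variety whose interior
is affine. A point of $B_g$ determines an admissible double cover, and hence a
stable hyperelliptic curve. For $g\ge2$, the coarse space of $\overline\calh_g$ is
the quotient of $B_g$ by the permutations of the marked points. Let
$V_g^f\subset B_g$ be the closed locus where the $p$-rank is at most $f$. By
\cite[Prop.~2.2]{GP},
\begin{equation}\label{Edim}
V_g^f\text{ is pure of dimension }g-1+f\qquad(0\le f\le g).
\end{equation}
The closure of any component of $\calh_g^f$ is the image of a component of $V_g^f$.

Let $N$ be a power of an odd prime $\ell\ne p$. For $g\ge2$, let $X_g$ parametrize
hyperelliptic curves of compact type, with a labeling of the $2g+2$ smooth
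ramification points and a symplectic level $N$ structure. It is a smooth variety,
finite and \'etale over the compact type locus of $\overline\calh_g$. It maps
finitely onto the compact type locus of $B_g$, and the fibers are the orbits of
$G=\Sp_{2g}(\ZZ/N)$. Let $X_g^f$ be the preimage of $V_g^f$. Each component of
$X_g^f$ dominates a component of $V_g^f$, and $G$ permutes transitively the
components over a given one. The group $G$ is generated by elementary symplectic
matrices, which have $\ell$-power order. Hence
\begin{equation}\label{Esmall}
G\text{ acts trivially on any set with fewer than $\ell$ elements.}
\end{equation}

\subsection{The boundary}

We recall the boundary of $B_g$; see \cite[\S4(b)]{CH} and \cite{Yam}, and
\cite[Ex.~9.2.8]{BLR} for the $p$-ranks. A boundary divisor splits the marked
points into two sets. Call it \emph{odd} or \emph{even} according to the parity
of their sizes.

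Let $\Lambda$ be a tree with $2g+2$ labeled legs, in which each vertex $v$ carries
an even number $2g_v+2\ge4$ of half-edges, legs included. Its closed stratum is
$B_\Lambda=\prod_vB_{g_v}$, of codimension $|\Lambda|-1$, where $|\Lambda|$ is the
number of vertices. The odd divisors are the case $|\Lambda|=2$. Both genus and
$p$-rank add over the vertices, so
\begin{equation}\label{Eodd}
V_g^f\cap B_\Lambda=\bigcup_{\sum f_v=f}\ \prod_vV_{g_v}^{f_v}
\qquad(0\le f_v\le g_v).
\end{equation}

Let $U_h=\overline M_{0,2h+3}$ be the universal rational curve over $B_h$, and let
$U_h^f$ be its part over $V_h^f$. For $h=0$, take $U_0=U_0^0$ to be a point. An
even divisor has the form $\Delta=U_{g_1}\times U_{g_2}$ with $g_1+g_2=g-1$. The
two halves of the double cover meet twice, which adds one to the $p$-rank. So
\begin{equation}\label{Eeven}
V_g^f\cap\Delta=\bigcup_{f_1+f_2=f-1}U_{g_1}^{f_1}\times U_{g_2}^{f_2}
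\qquad(0\le f_i\le g_i).
\end{equation}

\subsection{Genus two}

The Torelli map identifies $X_2$ with the moduli space of principally polarized
abelian surfaces with symplectic level $2N$ structure. The Hodge class $\lambda$
is ample, and the canonical class is $3\lambda$ \cite{FC}. We use three more facts.

\begin{itemize}
\item[(A1)] The reducible curves form ten disjoint smooth divisors, one for each
partition of the six labels into two triples. They are the zero divisors of the
ten even theta constants, so each has class $\lambda/2$.

\item[(A2)] The surface $Y=X_2^1$ has class $(p-1)\lambda$. Its only
singularities are ordinary double points at the finitely many superspecial points
\cite{Kob}. It is irreducible; see \cite{CO}.

\item[(A3)] The normalization of each component of the supersingular curve $X_2^0$
is a projective line on which $\lambda$ has degree $p-1$. Exactly $p^2+1$ of its
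points are superspecial. The curve $X_2^0$ is smooth away from the superspecial
points, and at each of those it has $p+1$ smooth branches with distinct tangents
\cite{Kob,MB,KO}.
\end{itemize}

The irreducibility in (A2) does not need the general theory of \cite{CO}. In the
Satake compactification, the closure of $Y$ is an ample divisor with finitely many
boundary points. If it were reducible, Grothendieck's connectedness theorem would
make two of its components meet along a curve, and $Y$ would have infinitely many
singular points.

\section{Boundary of the $p$-rank strata}\label{Sbound}

\subsection{Reaching a tree}

\begin{lemma}\label{Lboundary}
Let $g\ge2$ and let $Z$ be a component of $V_g^f$.
\begin{enumerate}
\item[(a)] Let $\Delta$ be an even divisor or a stratum $B_\Lambda$. Every
component of $Z\cap\Delta$ is a component of one of the products in \eqref{Eodd}
or \eqref{Eeven}. Moreover, $Z$ does not lie in the boundary.
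\item[(b)] $Z$ meets an odd divisor.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Edim}, these products are pure of dimension
$\dim Z-\operatorname{codim}\Delta$. Since $B_g$ is smooth, every component of
$Z\cap\Delta$ has at least this dimension. This proves (a).

Being complete and of positive dimension, $Z$ meets the boundary. Suppose that it
meets an even divisor, say with $g_1\ge1$. By (a), it contains $W_1\times W_2$
with $W_i$ a component of $U_{g_i}^{f_i}$. The map $U_{g_1}\to B_{g_1}$ is flat,
with fiber $\PP^1$ over the interior, and the interior meets every component of
$V_{g_1}^{f_1}$. So $W_1$ is the full preimage of such a component. We may
therefore slide the attaching point to one of the $2g_1+2$ marked points without
leaving $Z$. A node then separates the other $2g_1+1$ marked points from the rest,
and we are on an odd divisor.
\end{proof}

A \emph{type} is a pair $(\Lambda,I)$, where $\Lambda$ is a tree as above with all
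$g_v=1$, and $I$ is a set of $f$ vertices. A \emph{cell} of this type is a product
\[
\prod_{v\in I}B_1\times\prod_{v\notin I}\{\text{a supersingular point of }B_1\}
\ \subset\ B_\Lambda .
\]
Its general point is a tree of elliptic curves whose ordinary components are
indexed by $I$. It also contains trees all of whose components are supersingular.

\begin{proposition}\label{Psome}
Every component $Z$ of $V_g^f$ contains a cell.
\end{proposition}

\begin{proof}
If $g=1$, then $Z$ is a cell. Otherwise, by Lemma~\ref{Lboundary}, $Z$ contains
$Z_1\times Z_2$, where $Z_i$ is a component of $V_{g_i}^{f_i}$, $g_1+g_2=g$ and
$f_1+f_2=f$. By induction each $Z_i$ contains a cell, and the product of these two
cells is a cell.
\end{proof}

\subsection{Main intersection result}

\begin{theorem}\label{Ttree}
Let $g\ge2$. Every component $Z$ of $V_g^f$ contains a cell of every type. Hence
the closure of each component of $\calh_g^f$ contains a tree of $g$ elliptic curves
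with any prescribed dual graph of maximal degree at most $4$, and with any
prescribed set of $f$ ordinary components.
\end{theorem}

\begin{proof}
Let $g=2$. If $f\ge1$, then $Z=V_2^f$, by (A2) when $f=1$. If $f=0$, then $Z$ is a
complete curve in the compact type locus. By (A1) it meets all ten odd divisors,
and each point of intersection is a cell.

In general, suppose that $Z$ contains a cell of type $(\Lambda,I)$. Contract an
edge $vw$ of $\Lambda$ to obtain $\Lambda'$. By Lemma~\ref{Lboundary}(a), a
component of $Z\cap B_{\Lambda'}$ containing the cell is a product
$W\times\prod_{u\ne v,w}W_u$. The cell has generic $p$-rank $f$. So the $W_u$ are
factors of the cell, and $W$ is a component of $V_2^{f'}$ with
$f'=|I\cap\{v,w\}|$. Now apply the case $g=2$ to $W$. It shows that the set of
types occurring in $Z$ is closed under the following reversible move: divide the
six other half-edges at $v$ and $w$ into two triples in any way, and choose again
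which $f'$ of the two vertices lie in $I$.

These moves connect all types. If $\Lambda$ is not a path, then some interior
vertex $v$ of a longest path has a neighbor $w$ off that path. A move which
separates the two edges of the path at $v$ lengthens it. So we can reach a path.
On a path, every vertex has a leg, and a move can exchange any two legs at
adjacent vertices, or exchange the membership of two adjacent vertices in $I$.
This reaches every type on a path. Proposition~\ref{Psome} completes the proof.
\end{proof}

\section{Local structure at a supersingular chain}\label{Slocal}

Let $g\ge2$. A \emph{supersingular chain} is a point of $X_g$ whose curve is
$E_1\cup\dots\cup E_g$, where the $E_i$ are supersingular elliptic curves and the
$i$th node joins $E_i$ to $E_{i+1}$.

\subsection{The Hasse--Witt matrix}

\begin{proposition}\label{Plocal}
The completed local ring $R$ of $X_g$ at a supersingular chain has coordinates
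$a_1,\dots,a_g,t_1,\dots,t_{g-1}$ with the following properties. The $i$th node
persists exactly over $t_i=0$. In a suitable basis, Frobenius $F$ acts on
$H^1(\calo)$ of the universal curve by the symmetric tridiagonal matrix with
diagonal $(a_i)$ and off-diagonal $(t_i)$.
\end{proposition}

\begin{proof}
Let $\mm$ be the maximal ideal of $R$, and let $zw=\tau_i$ be the local equation
of the $i$th node. The $\tau_i$ are part of a system of coordinates, and their
common zero locus is the product of the deformation spaces of the $E_i$. Let
$\tau_{ij}$ be the product of the $\tau_m$ over the nodes between $E_i$ and $E_j$,
with $\tau_{ii}=1$.

Choose a section through a smooth point $P_j$ of $E_j$, with local equation
$\zeta_j$. The principal parts $1/\zeta_j$ define a basis $e_j$ of $H^1(\calo)$.
Write $Fe_j=\sum_iT_{ij}e_i$. Modulo $\tau_m$, the curve splits at the $m$th node
and $T$ is block diagonal. Thus $T_{ij}=\tau_{ij}c_{ij}$ with $c_{ij}\in R$. Modulo
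all the $\tau_m$, the entry $T_{ii}$ is the Hasse invariant of the deformation of
$E_i$, which has a simple zero \cite[12.4.3]{KM}. So the $T_{ii}$ and the $\tau_m$
are coordinates on $R$.

\emph{If $|i-j|=1$, then $c_{ji}$ is a unit.} Since $E_i$ is supersingular, it has
a function $h$ whose only pole is at $P_i$, with principal part $\zeta_i^{-p}$. The
differential $dh$ is regular. It is nonzero, for otherwise $h^{1/p}$ would have a
single simple pole. So it vanishes nowhere. Let $z$ and $w$ be coordinates on $E_i$
and $E_j$ at their common node, negated by the hyperelliptic involution. Then
$h=h_0+h_1z+\cdots$ with $h_1\ne0$. Choose a function $h'=1/w+O(w)$ on $E_j$ whose
only other pole is a simple pole at $P_j$.

Consider the hyperelliptic deformation over $k[\epsilon]/(\epsilon^2)$ which is
$zw=\epsilon$ at this node and is trivial elsewhere. On it, $h$ glues with
$h_0+\epsilon h_1h'$, and extends by constants over the other components. The
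principal parts of this function give $Fe_i=c\epsilon e_j$ with $c\ne0$. (We may
compute with constant sections, because $T\equiv0\bmod\epsilon$.) Hence
$T_{ji}\notin\mm^2$, as required.

\emph{Removing the other entries.} Suppose that $c_{ij}\in\mm^r$ whenever
$|i-j|\ge2$, as is true for $r=0$. For such a pair, let $m$ be the neighbor of $j$
on the side of $i$, and put $\mu=T_{ij}/T_{mj}\in\tau_{im}\mm^r$. An elementary
change of basis subtracts $\mu$ times row $m$ from row $i$, and then adds $\mu^p$
times column $i$ to column $m$. This kills $c_{ij}$. It alters $c_{il}$ by an
element of $\mm^r$ when $l$ lies beyond $j$, and it alters every other coefficient
by an element of $\mm^{r+1}$. For the row operation, this holds because
$c_{mm}\in\mm$, and because $\tau_{im}\tau_{ml}\in\tau_{il}\mm$ when $l$ and $i$ are
on the same side of $m$. For the column operation, it holds because $\mu\in\mm$
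and $\tau_{lm}$ divides $\tau_{li}\tau_{im}$.

Treating the pairs in order of increasing $|i-j|$ therefore replaces $r$ by $r+1$.
The changes of basis converge, and in the limit $T$ is tridiagonal. The
$c_{i,i\pm1}$ are still units, and the $T_{ii}$ are unchanged modulo the $\tau_m$.

Finally, multiplying each $e_i$ by a unit $d_i$ multiplies the unit
$T_{i,i+1}/T_{i+1,i}$ by $(d_{i+1}/d_i)^{p+1}$. Units of $R$ have $(p+1)$st roots,
so we can make $T$ symmetric. Its entries are then the required coordinates.
\end{proof}

\subsection{Counting branches}

Let $J_g^f\subset\mathbb A^{2g-1}$ be the cone of symmetric tridiagonal matrices $T$
for which $v\mapsto Tv^{(p)}$ has stable rank at most $f$. The completion of a
graded domain at its vertex is a domain. So Proposition~\ref{Plocal} identifies
the formal branches of $X_g^f$ at a supersingular chain with the components of
$J_g^f$. By \eqref{Edim} and \eqref{Eodd}, these have dimension $g-1+f$, and none
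lies in a hyperplane $t_i=0$.

\begin{lemma}\label{Ljacobi}
The cone $J_g^f$ has at most $p+1$ components. It is irreducible if $f\ge1$ or if
$g$ is odd.
\end{lemma}

\begin{proof}
Consider triples $(F,e,\phi)$, where $F$ is a $p$-linear endomorphism of a vector
space with basis $e,Fe,\dots,F^{g-1}e$, and $\phi$ is a linear form. Write
$F^ge=\sum_{j<g}b_jF^je$ and $s_j=\phi(F^je)$. The stable rank is at most $f$
exactly when $b_j=0$ for $j<g-f$. Such triples are thus parametrized by the affine
space $\mathbb A$ with coordinates $b_{g-f},\dots,b_{g-1},s_0,\dots,s_{g-1}$. Every
$s_j$ is a polynomial on $\mathbb A$. Put $H_0=1$ and
\[
H_m=\det\bigl(s_{i+j}^{\,p^{m-1-i}}\bigr)_{0\le i,j<m}\qquad(1\le m\le g).
\]
Then $H_m^{1/p^{m-1}}$ is the $m$th leading minor of the pairing between the linear
forms $(\phi F^i)^{1/p^i}$ and the vectors $F^je$.

Suppose that no $H_m$ vanishes. Gaussian elimination gives a unique basis
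$u_0,\dots,u_{g-1}$ with $u_m\in F^me+\langle e,\dots,F^{m-1}e\rangle$ and
$\phi(F^iu_m)=0$ for $i<m$. Moreover $\gamma_m:=\phi(F^mu_m)$ equals
$H_{m+1}/H_m^p$. Since $\phi F^i$ kills $Fu_m$ for $i<m-1$, we have
\[
Fu_m=u_{m+1}+\alpha_mu_m+\beta_mu_{m-1}\qquad(u_{-1}=u_g=0).
\]
Applying $\phi F^{m-1}$ gives $\beta_m^{p^{m-1}}=\gamma_m/\gamma_{m-1}$ for $m\ge1$.
In a rescaled basis $u_m/\rho_m$ with $\rho_0=1$, the matrix of $F$ is symmetric
exactly when $(\rho_m/\rho_{m-1})^{p+1}=\beta_m$ for all $m\ge1$.

Let $\widetilde{\mathbb A}$ be the cover of $\{H_1\cdots H_g\ne0\}\subset\mathbb A$
obtained by adjoining a $(p+1)$st root of each $H_m$. A point of
$\widetilde{\mathbb A}$ determines a $(p+1)$st root of each $\beta_m$, and all
choices of these roots occur. This defines a map $\widetilde{\mathbb A}\to J_g^f$.
It is continuous, being given by regular functions and $p$th roots. Its image is
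the dense set where no $t_i$ vanishes: for such a matrix, take $e$ and $\phi$ to be
the first basis vector and the first coordinate. So it suffices to count the
components of $\widetilde{\mathbb A}$. By Kummer theory, their number is the number
of tuples $(n_m)\in\{0,\dots,p\}^g$ for which $\prod H_m^{n_m}$ is a $(p+1)$st power
of a polynomial. Fix such a tuple.

Restrict to the subspace $b=0$, where $s_j=0$ for $j\ge g$. There $H_m$ is
homogeneous, and its antidiagonal gives
\begin{equation}\label{Eanti}
H_m\equiv\pm s_{m-1}^{1+p+\dots+p^{m-1}}\pmod{s_m,s_{m+1},\dots}.
\end{equation}
So each irreducible factor of $H_m$ lies in the ideal $(s_{m-1},s_m,\dots)$, while
$H_{m'}$ does not for $m'<m$. Thus the $H_m$ are pairwise coprime. For $m<g$, the
degree of $H_m$ in $s_0$ is exactly $p^{m-1}$, since the relevant cofactor has
powers of $s_m$ on its antidiagonal and is nonzero as in \eqref{Eanti}. Hence
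$n_m=0$ for $m<g$. This leaves at most $p+1$ tuples.

If $g$ is odd, the exponent in \eqref{Eanti} for $m=g$ is $1$ modulo $p+1$, so
$n_g=0$. If $f\ge1$, restrict instead to the subspace $F^ge=F^{g-1}e$, where
$s_j=s_{g-1}$ for $j\ge g$. Subtracting from each column the next one gives
$H_g=\pm s_{g-1}(s_{g-2}-s_{g-1})^{p+\dots+p^{g-1}}$. This has a simple factor, so
again $n_g=0$.
\end{proof}

\section{Monodromy and endomorphism rings}\label{Smono}

\subsection{A lemma for $p$-rank zero}

Call a point of $X_2^0$ a \emph{junction} if it lies on one of the six divisors in
(A1) whose partition separates the labels $1$ and $2$. Group the components of
$X_2^0$ into \emph{clusters}, by the equivalence relation generated by meeting at a
junction.

\begin{lemma}\label{Lhodge}
There are at most $p+1$ clusters. If $\ell>p$, then $\Sp_4(\ZZ/N)$ preserves each of
them.
\end{lemma}

\begin{proof}
Blow up the superspecial points $y$ of $Y$. By (A2), the result is a smooth
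irreducible surface with canonical class $(p+2)\lambda$, and its exceptional curves
satisfy $L_y^2=-2$. By (A3), the components of $X_2^0$ become disjoint smooth
rational curves $M$. Adjunction gives $M^2=-2-(p+2)(p-1)=-p(p+1)$.

The cone $J_2^0$ is a union of lines not contained in $t_1=0$, so the branches of
$X_2^0$ cross the divisors in (A1) transversally. Hence $6\cdot(p-1)/2=3(p-1)$ of
the $p^2+1$ superspecial points of each $M$ lie over junctions.

For a set $\Sigma$ of $m$ of the curves $M$, put $r_y=\sum_{M\in\Sigma}M\cdot L_y$
and $D_\Sigma=\sum_{M\in\Sigma}M+\frac12\sum_yr_yL_y$. If $\Sigma$ is a cluster,
then $r_y$ is $0$ or $p+1$ at each junction, and so
\[
D_\Sigma^2=-mp(p+1)+\tfrac12\sum_yr_y^2
\ \ge\ -mp(p+1)+\tfrac m2\bigl(p^2+1+3p(p-1)\bigr)\ \ge\ \tfrac m2(p-1)^2.
\]
The last step uses $p\ge3$. Let $D$ be the divisor attached to the set of all $n$
curves $M$. Then $D\cdot L_y=0$, and $D\cdot M=d:=(p+1)(p-1)^2/2$. So $D^2=nd>0$ and
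$D\cdot D_\Sigma=md$. On a smooth projective compactification, the Hodge index
theorem gives $D^2D_\Sigma^2\le(D\cdot D_\Sigma)^2$. Therefore $m\ge n/(p+1)$.

If $\ell>p$, then $\ell>p+1$, and the second assertion follows from \eqref{Esmall}.
\end{proof}

\subsection{Monodromy of the $p$-rank strata}

\begin{lemma}\label{Lmove}
Let $g\ge2$. Assume that $f\ge1$, or that $f=0$, $g\ge3$ and $\ell>p$. Suppose that
a component $Z$ of $X_g^f$ contains a supersingular chain $x$. Then, for each
$i<g$, it contains every point obtained by composing the level structure of $x$
with an element of $\Sp(E_i[N]\oplus E_{i+1}[N])$.
\end{lemma}

\begin{proof}
Give $E_i\cup E_{i+1}$ a level structure. Label its ramification points so that
$1$ lies on $E_i$, $2$ lies on $E_{i+1}$, and the rest of the chain is attached only
at these points. This defines a junction $y\in X_2$. Replacing $E_i\cup E_{i+1}$ by
a varying curve of genus two gives a clutching map $\kappa:X_2\to X_g$ with
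$\kappa(y)=x$. It preserves $p$-ranks and takes junctions to supersingular chains.
We must show that $\kappa$ maps the $\Sp_4(\ZZ/N)$-orbit of $y$ into $Z$.

If $f\ge1$, then by Lemma~\ref{Ljacobi} $Z$ is the only component of $X_g^f$ through
$x$. So it contains the irreducible set $\kappa(Y)$, and $Y$ contains the orbit.

Let $f=0$. By Lemma~\ref{Lhodge}, it suffices to show that $\kappa$ maps the cluster
through $y$ into $Z$. For this it is enough to prove that if a component $M$ of
$X_2^0$ contains a junction $y'$ with $\kappa(y')\in Z$, then $\kappa(M)\subset Z$.

A branch of $Z$ at $\kappa(y')$ corresponds to a component $K$ of $J_g^0$. Choose
three consecutive indices including $i$ and $i+1$. Set to zero the $g-3$
coordinates $t_m$ outside this $3\times3$ block. This cuts $J_g^0$ down to a copy
of $J_3^0$, which is irreducible of dimension $2$ by Lemma~\ref{Ljacobi}. It cuts
$K$ down to a set of dimension at least $(g-1)-(g-3)=2$. So $K$ contains this copy
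of $J_3^0$. Along $\kappa(M)$ the $p$-rank is $0$ and every node but the $i$th
persists. So $\kappa$ maps the formal germ of $M$ at $y'$ into $K$, and hence
$\kappa(M)\subset Z$.
\end{proof}

\begin{theorem}\label{Tmono}
Let $S$ be an irreducible component of $\calh_g^f$ and let $\ell\ne p$ be an odd
prime. Assume that $1\le f\le g$, or else that $f=0$, $g\ge3$ and $\ell>p$. Then
$\mathsf M_\ell(S)\cong\Sp_{2g}(\ZZ/\ell)$ and
$\mathsf M_{\ZZ_\ell}(S)\cong\Sp_{2g}(\ZZ_\ell)$.
\end{theorem}

\begin{proof}
For $g=1$, this is Igusa's theorem that modular curves are irreducible in
characteristic $p$ \cite{KM}. Let $g\ge2$ and $N=\ell^n$, and let $Z$ be a component
of $X_g^f$ over $S$. By Theorem~\ref{Ttree}, $Z$ contains a supersingular chain $x$.

The subgroups $\Sp(E_i[N]\oplus E_{i+1}[N])$ generate $\Sp(\bigoplus E_i[N])$.
Indeed, the group they generate contains all permutations of the summands, and
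hence all elementary symplectic matrices. By Lemma~\ref{Lmove}, $Z$ therefore
contains the whole $G$-orbit of $x$. Equivalently, every $G$-translate of $Z$
passes through $x$. By Lemma~\ref{Ljacobi}, there is only one translate if $f\ge1$,
and there are at most $p+1<\ell$ if $f=0$. By \eqref{Esmall}, $Z$ is $G$-stable in
both cases.

It follows that a dense open subset of $Z$ maps onto the $G$-torsor of level $N$
structures over $S$. This torsor is therefore connected, and its monodromy group is
$G$. Take $n=1$ for the first assertion, and the limit over $n$ for the second.
\end{proof}

\subsection{Two corollaries}

\begin{corollary}\label{Cend}
If $g\ge2$ and $(g,f)\ne(2,0)$, then the Jacobian $A$ at each geometric generic
point of $\calh_g^f$ has $\End(A)=\ZZ$. In particular, $A$ is simple and is not
supersingular.
\end{corollary}

\begin{proof}
Take $\ell>p$, and let $Z$ be a component of $X_g^f$ at level $\ell$ over the given
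point. By the preceding proof, its preimage at each level $\ell^n$ is irreducible.
So the Galois group of $k(Z)$ acts on $T_\ell A$ with open image in
$\Sp_{2g}(\ZZ_\ell)$. Each endomorphism of $A$ is defined over a finite extension of
$k(Z)$. It therefore commutes with an open subgroup of $\Sp_{2g}(\ZZ_\ell)$, and
acts on $T_\ell A$ as a scalar. Since $\End(A)\otimes\ZZ_\ell$ acts faithfully,
$\End(A)=\ZZ$.
\end{proof}

\begin{corollary}\label{Cirr}
If $1\le f\le g$, then $\calh_g^f$ is irreducible.
\end{corollary}

\begin{proof}
We may assume that $g\ge2$. Fix a path $\Lambda$ with labeled legs and all $g_v=1$.
By Theorem~\ref{Ttree}, each component $Z$ of $X_g^f$ contains a supersingular
chain over $B_\Lambda=B_1^g$. The inclusion $\kappa(Y)\subset Z$ from the proof of
Lemma~\ref{Lmove} lets us replace two adjacent coordinates by arbitrary
supersingular points of $B_1$. Since $Z$ is also $G$-stable, it contains every
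supersingular chain over $B_\Lambda$. By Lemma~\ref{Ljacobi}, only one component
passes through such a point.
\end{proof}

\begin{thebibliography}{BDGPY25}

\bibitem[AP11]{AP}
J.~D. Achter and R.~Pries, \emph{The $p$-rank strata of the moduli space of
hyperelliptic curves}, Adv. Math. \textbf{227} (2011), 1846--1872. Statements and
numbering are quoted from arXiv:0902.4637.

\bibitem[BLR90]{BLR}
S.~Bosch, W.~L\"utkebohmert and M.~Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BDGPY25]{BDGPY}
T.~Bouchet, E.~Davis, S.~R. Groen, Z.~Porat and B.~York, \emph{Heuristics for
(ir)reducibility of $p$-rank strata of the moduli space of hyperelliptic curves},
arXiv:2506.06457.

\bibitem[CO11]{CO}
C.-L. Chai and F.~Oort, \emph{Monodromy and irreducibility of leaves}, Ann. of
Math. \textbf{173} (2011), 1359--1396.

\bibitem[CH88]{CH}
M.~Cornalba and J.~Harris, \emph{Divisor classes associated to families of stable
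varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{21} (1988), 455--475.

\bibitem[FvdG04]{FvdG}
C.~Faber and G.~van der Geer, \emph{Complete subvarieties of moduli spaces and the
Prym map}, J. Reine Angew. Math. \textbf{573} (2004), 117--137.

\bibitem[FC90]{FC}
G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.

\bibitem[GP05]{GP}
D.~Glass and R.~Pries, \emph{Hyperelliptic curves with prescribed $p$-torsion},
Manuscripta Math. \textbf{117} (2005), 299--317. Numbering is quoted from
arXiv:math/0401008.

\bibitem[KO87]{KO}
T.~Katsura and F.~Oort, \emph{Families of supersingular abelian surfaces},
Compositio Math. \textbf{62} (1987), 107--167.

\bibitem[KM85]{KM}
N.~M. Katz and B.~Mazur, \emph{Arithmetic moduli of elliptic curves}, Princeton
University Press, 1985.

\bibitem[Kob75]{Kob}
N.~Koblitz, \emph{$p$-adic variation of the zeta-function over families of
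varieties defined over finite fields}, Compositio Math. \textbf{31} (1975),
119--218.

\bibitem[MB81]{MB}
L.~Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur
$\PP^1$}, Ast\'erisque \textbf{86} (1981), 109--140.

\bibitem[Mos75]{Mos}
J.~Moser, \emph{Finitely many mass points on the line under the influence of an
exponential potential -- an integrable system}, Lecture Notes in Phys. \textbf{38},
Springer, 1975, 467--497.

\bibitem[Nor83]{Nori}
M.~V. Nori, \emph{Zariski's conjecture and related problems}, Ann. Sci. \'Ecole
Norm. Sup. \textbf{16} (1983), 305--344.

\bibitem[Yam04]{Yam}
K.~Yamaki, \emph{Cornalba--Harris equality for semistable hyperelliptic curves in
positive characteristic}, Asian J. Math. \textbf{8} (2004), 409--426.

\end{thebibliography}
\end{document}
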